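\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\ba}{{\mathbf{a}}}
\newcommand{\bi}{{\mathbf{i}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\fs}{{\mathfrak{s}}}
\newcommand{\ft}{{\mathfrak{t}}}
\newcommand{\sr}{{\mathsf{r}}}
\newcommand{\su}{{\mathsf{u}}}
\newcommand{\sn}{{\mathsf{n}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
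\newtheorem{abschnitt}[thm]{}

\begin{document}

\title{Left cells, $W$-graphs and constructible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a finite Coxeter group with a positive weight function. We prove
that two left cells which carry isomorphic representations of $W$ have the
same $W$-graph: once the elements of the cells are suitably matched, the
matrices of the Hecke algebra agree entry by entry, signs included. The
representations that occur are the constructible ones, which therefore
classify the $W$-graphs of the left cells. This sharpens a theorem of Geck,
which determines the left cell representations up to isomorphism over $\C$
under Lusztig's conjectures (P1)--(P15). No conjecture is assumed here.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite Coxeter group and let $L$ be a weight function which is
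positive on the generators. A left cell $\Gamma$ of $W$ comes with a
$W$-graph, that is, with an explicit matrix representation of the
Iwahori--Hecke algebra over $\Z[v,v^{-1}]$. Putting $v=1$ and forgetting the
basis leaves a complex representation $[\Gamma]$ of $W$. Lusztig \cite{Lu86}
identified these representations with the constructible ones for Weyl groups
with equal parameters. Geck \cite{Ge05} did so for every $W,L$ satisfying the
conjectures (P1)--(P15) of \cite[Chap.~14]{Lu03}.

We show that nothing is lost in passing from the $W$-graph to $[\Gamma]$. For
every $W$ and $L$, \emph{the constructible representations are in bijection
with the isomorphism classes of $W$-graphs of left cells}; see
Theorem~\ref{main}. In particular, the module of a left cell over
$\Z[v,v^{-1}]$, and each of its modular reductions, depends only on its
character. The theorem has no conjectural hypothesis. Although the structure
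constants may be negative for unequal parameters, the isomorphisms involve no
changes of sign.

For the symmetric group, this is a theorem of Kazhdan and Lusztig
\cite[Theorem~1.4]{KL}. Geck \cite{Ge06} proved it in the asymptotic case in
type $B_n$. In both cases all left cell representations are irreducible. For
Weyl groups with equal parameters, it follows from the description of the ring
$J$ by Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}, as we recall in
Section~7. In type $H_4$, Alvis \cite{Al08} found by computer that left cells
with the same character give isomorphic subrings of $J$.

Our main tool, introduced in Section~3, is the algebra of limits of right
multiplications as $v\to\infty$. It is a form of Geck's theory of leading
matrix coefficients \cite{Ge02}, and we combine it with Rouquier's idea
\cite{Ro} of exploiting the integrality of idempotents. Section~4 relates
this algebra to the left cells in type $B_n$ by moving the parameters across
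walls, in the spirit of Bonnaf\'e \cite{Bo}. The role of $T_{w_0}$ there was
suggested by \cite{Lu15}.

In Section~5 we determine the signs of the leading matrix coefficients in type
$B_n$ for a non-integral ratio of parameters. The local rules which appear are
those of domino insertion; compare \cite{BGIL}. Integral ratios are treated in
Section~6, using intertwiners modelled on those of Brundan--Kleshchev
\cite{BK} and the combinatorics of arcs from \cite{LM}, \cite{BS}. Section~7
deals with the other types. It uses published tables, but no new computer
calculation.

\section{The $W$-graph of a left cell}

We follow the notation of \cite{Lu03}. Let $S$ be the set of generators of
$W$, let $A=\Z[v,v^{-1}]$ and $v_s=v^{L(s)}$. The Hecke algebra $H$ has the
standard basis $\{T_w\}$, with $(T_s-v_s)(T_s+v_s^{-1})=0$. It also has the
bar-invariant basis $\{c_w\}$, where
$c_w-T_w\in\sum_y v^{-1}\Z[v^{-1}]T_y$. Write
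$c_xc_y=\sum_z h_{x,y,z}c_z$.

For a left cell $\Gamma$, the matrices $(h_{x,y,z})_{z,y\in\Gamma}$ define an
$H$-module $[\Gamma]_A$. Those with $x\in S$ are the \emph{$W$-graph} of
$\Gamma$. Setting $v=1$ gives the $\C[W]$-module $[\Gamma]$. The set
$\Con(W)$ of constructible representations is generated from the trivial group
by truncated induction from parabolic subgroups and tensoring with $\sgn$; see
\cite[22.1]{Lu03}. Our $[\Gamma]$ differs from that of \cite{Ge05} by $\sgn$,
which is immaterial here.

\begin{defn}[See \cite{Ge06}]
Two left cells are \emph{equivalent}, written $\Gamma\approx\Gamma'$, if there
is a bijection $\Gamma\to\Gamma'$, $y\mapsto y'$, such that
\[ h_{x,y,z}=h_{x,y',z'}\qquad\text{for all $x\in W$ and $y,z\in\Gamma$}.\]
\end{defn}

\begin{thm}\label{main}
Let $W$ be any finite Coxeter group and $L$ any positive weight function.
\begin{itemize}
\item[(a)] The representations $[\Gamma]$ are exactly the constructible ones.
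\item[(b)] If $[\Gamma]\cong[\Gamma']$, then $\Gamma\approx\Gamma'$.
\end{itemize}
Thus $\Gamma\mapsto[\Gamma]$ induces a bijection from the equivalence classes
of left cells onto $\Con(W)$.
\end{thm}

\begin{abschnitt}{\bf Known cases of (P1)--(P15).}\label{known}
These properties hold when $W$ is irreducible and not of type $B_n$. They also
hold in type $B_n$ when $b>(n-1)a$, where $L(t)=b$ and $L(s_i)=a$ for the
usual generators $t,s_1,\dots,s_{n-1}$. The weights may lie in any totally
ordered abelian group. See \cite[Chap.~15]{Lu03}, \cite{Ge11} and
\cite[Chap.~2]{GJ}. In these cases (a) is the theorem of \cite{Ge05}.

It suffices to prove Theorem~\ref{main} for irreducible $W$. Indeed, left
cells, their $W$-graphs and constructible representations are compatible with
direct products. For (b) we also need that proportional constructible
representations of an irreducible group are equal. In type $B_n$ they are
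multiplicity-free. In the other types they satisfy $\sum_E[P:E]/f_E=1$, by
\cite[Lemma~4.6]{Ge05}; the numbers $f_E$ are recalled below.
\end{abschnitt}

\section{Cells and limits}

From now on we allow $L$ to take real values. Let $K$ be the real closed field
of series $\sum_{g\in\R}a_gv^g$ with real coefficients, in which every
non-empty set of occurring exponents has a largest element. A series is
\emph{bounded} if its degree is $\leq0$, and its \emph{limit} is then its
constant term. The same terms apply to vectors and matrices. Orthogonal
matrices and orthogonal projections are bounded.

\begin{abschnitt}{\bf The algebra $\cA$.}\label{alg}
Give $H_K$ the scalar product for which the $T_w$ are orthonormal, and put
$T_w^*=T_{w^{-1}}$. Let $R(h)$ be the matrix of right multiplication by
$h\in H_K$. Its transpose is $R(h^*)$. We call $h$ bounded if $R(h)$ is, and
set
\[ \cA=\{\lim R(h)\mid h \text{ bounded}\}\subseteq\End(\R^W).\]
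Left multiplications define an algebra $\cA'$ in the same way.

Each $E\in\Irr(W)$ gives a matrix representation $\rho_E$ of $H_K$ in which
$*$ becomes transposition \cite{Ge02}. The central element $\pi=T_{w_0}^2$
acts by $v^{2\omega(E)}$, where $\omega(E)$ is the scalar by which the sum of
all reflections, weighted by the parameters of their classes, acts on $E$. The
Schur element $c_E$ has leading term $f_Ev^{2\ba'_E}$, where
\[ \ba'_E=\ba_{E\otimes\sgn}=\ba_E+\omega(E);\]
see \cite[9.2.2, 9.4.3]{GP}. The Schur relations say that
\begin{equation}\label{iso}
h\mapsto\bigl(c_E^{-1/2}\rho_E(h)\bigr)_E\quad\text{is an isometry }\
H_K\to\textstyle\bigoplus_E M_{\dim E}(K).
\end{equation}
Hence $h$ is bounded if and only if all $\rho_E(h)$ are. The limit of
\eqref{iso} identifies $\R^W$ with $\bigoplus_EM_{\dim E}(\R)$, and $\cA,\cA'$
with the right and left multiplications. So $\cA$ and $\cA'$ are closed under
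transposition and are each other's commutants. We write
$\cA=\bigoplus_E\cA_E$, and $\bar E$ for the simple module of $\cA_E$.

For $\Omega\subseteq W$, let $e_\Omega$ be the coordinate projection onto
$\R^\Omega$. An orthogonal projection with integer entries is of this form,
since each diagonal entry is the sum of the squares in its row.
\end{abschnitt}

\begin{defn}
Given a basis, call a space of vectors or matrices \emph{constant} if it is
spanned by elements with real coordinates. Let $F_g\subseteq H_K$ be the sum
of the eigenspaces of $\pi$ with eigenvalue of degree $\geq g$. We consider
the following property.
\begin{itemize}
\item[(C)] Every $F_g$ is constant with respect to $\{c_w\}$, and the right
multiplications on each layer $F_g/F_{>g}$ form a constant space of matrices.
\end{itemize}
\end{defn}

\begin{lem}\label{cells}
Assume (C).
\begin{itemize}
\item[(a)] $e_\Omega\in\cA$ if and only if $\Omega$ is a union of left cells.
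\item[(b)] If $\varepsilon$ is a bounded idempotent and
$\lim R(\varepsilon)=e_\Omega$, then
$H_K\varepsilon\cong\bigoplus_{\Gamma\subseteq\Omega}[\Gamma]_K$. In
particular, $e_\Gamma$ has rank $[\Gamma:E]$ on $\bar E$.
\item[(c)] $\Gamma\approx\Gamma'$ if and only if $\cA$ contains the matrix of
a bijection $\Gamma\to\Gamma'$, extended by zero.
\end{itemize}
\end{lem}

\begin{proof}
The spectral projections of $\pi$ are orthogonal. Their entries have integer
coefficients, because differences of distinct eigenvalues have leading
coefficient $\pm1$. So their limits are coordinate projections. Since $F_g$ is
constant, it is therefore spanned by some of the $c_w$.

Let $\tilde c_w$ be the component of $c_w$ in the eigenspace of its own layer.
Then $\lim\tilde c_w=\lim T_w$. In the basis $\{\tilde c_w\}$ the right
multiplications form a constant algebra, which must be $K\cA$. The left
multiplications thus form $K\cA'$. Left multiplication by $c_x$ has the entry
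$h_{x,y,z}$ when $y,z$ are in the same layer, and $0$ otherwise.

Hence the left cells are the strong components of the graph of non-zero
entries of $\cA'$. This graph is symmetric, so $\Omega$ is a union of left
cells exactly when $e_\Omega$ commutes with $\cA'$. This proves (a). For (b),
let $\varepsilon'$ be the idempotent which acts on the right by $e_\Omega$ in
the basis $\{\tilde c_w\}$. Then $\varepsilon-\varepsilon'$ has limit $0$, so
$\rho_E(\varepsilon)$ and $\rho_E(\varepsilon')$ have the same rank. Finally,
a bijection is an equivalence exactly when it commutes with $K\cA'$.
\end{proof}

\begin{lem}\label{PC}
If (P1)--(P15) hold, then so does (C), and $\cA$ is the algebra of right
multiplications of $J_\R$ in the basis $\{t_w\}$.
\end{lem}

\begin{proof}
On the module of a two-sided cell $\mathbf c$, we have
$\omega=\ba(\mathbf c)-\ba(w_0\mathbf c)$ by \cite[20.6, 21.5]{Lu03} (see
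\cite[Chap.~2]{GJ} for real weights). Multiplication by $w_0$ reverses the
order on two-sided cells. By (P4) and (P11), $\omega$ therefore increases
strictly as $\mathbf c$ goes down. So $F_g$ is spanned by some of the $c_w$,
and each layer is a direct sum of two-sided cell modules.

Expand the matrix of right multiplication by $c_y$ on such a module in powers
of $v$. By (P15), each coefficient commutes with the left multiplications, and
so is itself a right multiplication. This proves (C). The coefficient of
$v^{\ba(\mathbf c)}$ is right multiplication by $t_y$. These span $\cA$, by
dimension.
\end{proof}

\begin{abschnitt}{\bf Parabolic subgroups.}\label{par}
Assume (C) for $W$ and $W_I$, and let $Y_I$ be the set of minimal
representatives of $W/W_I$. The algebra $\cA_I$ of $W_I$ embeds in $\cA$,
acting on the second factor of $W=Y_I\times W_I$. The restriction of $\bar E$
to $\cA_I$ decomposes like that of $E$ to $W_I$.

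By Lemma~\ref{cells}, a left cell of $W$ is contained in $Y_I\Gamma'$ for a
unique left cell $\Gamma'$ of $W_I$. We say that it \emph{lies over}
$\Gamma'$. An equivalence $\Gamma'\to\Gamma''$ gives a bijection
$Y_I\Gamma'\to Y_I\Gamma''$ in $\cA$. It maps each left cell over $\Gamma'$ to
an equivalent left cell over $\Gamma''$.

The limit of $R(c_s)/(v_s+v_s^{-1})$ is the projection onto $\{w\mid ws<w\}$.
We call $s$ a \emph{descent} of $\Gamma$ if $\Gamma$ lies in this set. If $st$
has order $3$, the equivalence between the two middle cells of
$\langle s,t\rangle$ gives the \emph{star operation} of \cite{KL}. It is an
involution on the left cells having exactly one of $s,t$ as a descent. It
exchanges these two descents and preserves those commuting with $s$ and $t$.

Suppose that $E$ occurs at most once in each $[\Gamma]$. Then $\bar E$ is an
orthogonal sum of lines, indexed by the left cells in which $E$ occurs. We
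identify these cells with their lines. The number of lines whose descent set
contains $I$ is the dimension of the $W_I$-fixed space of $E$.
\end{abschnitt}

\section{Varying the parameters in type $B_n$}

\begin{prop}\label{wall}
Property (C) holds in type $B_n$ for all real $a,b>0$.
\end{prop}

\begin{proof}
Put $\xi=b/a$, and replace $v^a,v^b$ by indeterminates $q,Q$. An irrational
$\xi$ orders the monomials $q^iQ^j$ by $i+j\xi$. A rational $\xi$ gives two
total orders $\xi^+,\xi^-$, the limits from the right and from the left.
Property (C) makes sense over $\R(q,Q)$ for each of these orders.

The basis $\{c_w\}$ and the filtration depend on only finitely many
inequalities between monomials. So the validity of (C) is locally constant at
an irrational $\xi$. For $\xi^\pm$ it is the same as at the nearby irrationals
on that side. By (\ref{known}) and Lemma~\ref{PC}, (C) holds for $\xi>n-1$.
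Considering the supremum of the irrationals at which it fails, we see that it
suffices to prove:
\begin{center}
\emph{for rational $\xi$, (C) for $\xi^+$ implies (C) for $\xi$ and for
$\xi^-$.}
\end{center}

Take $a,b\in\Z$, and put $q=v^a$, $Q=v^bz$ and $\Lambda=\R[z,z^{-1}]$. The bar
involution inverts both $v$ and $z$. The order $\xi^\pm$ compares degrees in
$v$ first, and then has $z^{\pm1}>1$. We call a space $\pm$-constant if it is
constant for the corresponding basis $\{c_w^\pm\}$.

\smallskip
\emph{Step 1: the layers at the wall.} Both bases are $\Lambda[v^{-1}]$-bases
of $\mathcal L=\bigoplus_w\Lambda[v^{-1}]T_w$. So both are $\Lambda$-bases of
\[ U=\mathcal L\cap\overline{\mathcal L}\cong\mathcal L/v^{-1}\mathcal L.\]
The constant term in $v$ of the scalar product is a unimodular form
$\langle\ ,\ \rangle$ on $U$. The Gram matrix of $\{c_w^+\}$ tends to the
identity as $z\to\infty$, and that of $\{c_w^-\}$ does so as $z\to0$.

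The eigenvalues of $\pi$ are monomials $v^kz^m$. Let $F_k$ be the sum of the
eigenspaces with $v$-degree $\geq k$. It is $+$-constant by hypothesis, hence
spanned by $F_k\cap U$. The orthogonal projection onto $F_k$ has entries in
$\Lambda[[v^{-1}]]$, because a difference of eigenvalues with distinct $k$ is
a unit of $\Lambda((v^{-1}))$. Its constant term is an orthogonal projection
of $U$ onto $F_k\cap U$. Thus $F_k\cap U$ is unimodular, and so is
\[ U_k=(F_k\cap U)/(F_{k+1}\cap U),\]
viewed as an orthogonal complement.

Consider $v^{-k}\pi$ on $F_k/F_{k+1}$, in a basis of $U_k$ which is real with
respect to $\{c_w^+\}$. Its matrix has entries in $\Lambda[v,v^{-1}]$. It is a
$\Lambda$-combination of orthogonal projections, so these entries have
$v$-degree $\leq0$. The same is true of its inverse, which is its bar
conjugate because $\bar\pi=\pi^{-1}$. Hence the entries lie in $\Lambda$, and
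the eigenspaces are defined over $\R(z)$.

Each eigenspace maps isomorphically, over $\R(z)$, onto a layer for $\xi^+$.
By hypothesis, the right multiplications on $F_k/F_{k+1}$ are therefore
spanned by an $\R(z)$-subalgebra $\cB$ of $\End(\R(z)\otimes U_k)$. Taking
constant terms of adjoints shows that $\cB$ is closed under adjoints for
$\langle\ ,\ \rangle$, and that the eigenspaces are orthogonal for this form.

\smallskip
\emph{Step 2: (C) for $\xi$.} Put $z=1$. Then $U$ specializes onto the space
of bounded bar-invariant elements, which is $\bigoplus_w\R c_w$. The $F_k$
specialize to the filtration for $\xi$, which is thus constant. The algebra
$\cB\cap\End_\Lambda(U_k)$ specializes to a real algebra of dimension
$\operatorname{rank}U_k$. Its $K$-span contains the right multiplications on
the layer, and equals them by dimension.

\smallskip
\emph{Step 3: the filtration for $\xi^-$.} Let $N$ be a bar-stable direct
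summand of $U$, let $\nu$ generate its top exterior power, and put
$\delta(N)=\langle\nu,\bar\nu\rangle\in\Lambda$. Suppose that the coordinates
of $\nu$ for one of our two bases have lowest exponent $l$ and highest
exponent $l'$. Then $\bar\nu$ is $z^{-l-l'}\nu$ up to sign. For $\{c^+_w\}$,
the highest exponent in $\delta(N)$ is therefore $l'-l$. For $\{c^-_w\}$, the
lowest exponent in $\delta(N)$ is $l-l'$. Thus
\begin{equation}\label{crit}
N\text{ is $+$-constant}\iff\operatorname{high}\delta(N)=0,\qquad
N\text{ is $-$-constant}\iff\operatorname{low}\delta(N)=0.
\end{equation}

Since $F_k\cap U$ is unimodular, its $\delta$ is a monomial. So $F_k$ is
$-$-constant as well. Hence $U_k$ inherits both real structures. Their Gram
matrices are regular and positive definite at $\infty$ and at $0$,
respectively. So \eqref{crit} also holds in $U_k$, and $\delta(U_k)$ is a real
number.

Let $N_{>m}$ be the intersection of $U_k$ with the sum of the eigenspaces for
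$v^kz^j$, $j>m$. Define $N_{\geq m},N_{\leq m},N_{<m}$ similarly. Then
$N=N_{>m}$ and $N'=N_{\leq m}$ are orthogonal complements of each other in a
unimodular lattice. So $\delta(N)$ and $\delta(N')$ differ by a unit of
$\Lambda$.

If $\nu\wedge\nu'$ is $\vartheta$ times a generator of the top exterior power
of $U_k$, then
\[ \delta(N)\delta(N')=\vartheta\bar\vartheta\,\delta(U_k),\]
which is bar-invariant. These two facts give
$\operatorname{low}\delta(N')=-\operatorname{high}\delta(N)=0$. So every
$N_{\leq m}$ is $-$-constant, and hence so is the filtration for $\xi^-$.

\smallskip
\emph{Step 4: the algebras for $\xi^-$.} Let $\cB^+$ and $\cB^-$ be the
algebras induced by $\cB$ on $N_{\geq m}/N_{>m}$ and $N_{\leq m}/N_{<m}$. These
lattices are dual to each other, and $\cB^-$ is the transpose of $\cB^+$. Let
$\Pi^\pm$ be the projection of the full matrix algebra onto the semisimple
algebra $\cB^\pm$ which is orthogonal for $\tr(xy)$.

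By hypothesis $\Pi^+$ is a real matrix. By duality, $\Pi^-$ has entries in
$\Lambda$ in a basis which is real with respect to $\{c_w^-\}$. Since $\cB^-$
is closed under adjoints, $\Pi^-$ is also orthogonal for $\tr(xy^*)$. This
form is regular and positive definite at $z=0$, so $\Pi^-$ has no pole there.
Finally, $\Pi^-$ is bar-invariant. So it is a real matrix, and $\cB^-$ is
constant.
\end{proof}

\section{Type $B_n$: non-integral ratio}

We rescale $L$ so that $a=1$ and $b=\xi$. Let
$W_k=\langle t,s_1,\dots,s_{k-1}\rangle$ and $T_k=T_{s_k}$. Put $X_1=T_t$ and
$X_{k+1}=T_kX_kT_k$.

\begin{abschnitt}{\bf The orthogonal form.}\label{semi}
Represent a bipartition $\lambda=(\lambda^1,\lambda^2)$ by beads at the
positions $\lambda^1_i-i+\xi$ on a first runner $\xi+\Z$ and $\lambda^2_i-i$
on a second runner $\Z$ ($i\geq1$). The other positions are holes. A
\emph{step} $\mu\to\lambda$ adds a box, that is, moves a bead from $y-1$ to
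$y$. We call $y$ its \emph{content}, and put $x=\epsilon v^{2y-\xi}$, where
$\epsilon=1$ on the first runner and $\epsilon=-1$ on the second.

The module $E_\lambda$ has an orthonormal basis indexed by the paths $\ft$ of
$n$ steps from $\varnothing$ to $\lambda$. This is Hoefsmit's construction
\cite[\S10.1]{GP} in orthonormal form. The element $X_k$ acts on $\ft$ by the
value $x_k$ of its $k$th step. The matrix of $T_k$ has at $\ft$ the diagonal
entry $d$ below. If steps $k$ and $k+1$ can be interchanged, giving $\ft'$, it
also has the entry $o>0$ at $(\ft,\ft')$:
\[ d=\frac{v-v^{-1}}{1-x_k/x_{k+1}},\qquad
o^2=\frac{(x_k-v^2x_{k+1})(x_k-v^{-2}x_{k+1})}{(x_k-x_{k+1})^2}.\]

Put $\phi(u)=\min(1,\max(0,u))$ and $G_\mu(u)=\sum_h\phi(u-h)$, summed over
the holes $h$ of $\mu$. The slope of $G_\mu$ at $u$ is the number of holes in
$(u-1,u)$, so it is $0$, $1$ or $2$. We have $G_\mu(u)=0$ for $u\ll0$ and
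$G_\mu(u)=2u-\xi$ for $u\gg0$. For a step $\mu\to\lambda$ of content $y$, put
$g=G_\mu(y)$. Then
\begin{equation}\label{aprime}
\ba'_{E_\lambda}=\text{the sum of $g$ over the steps of any path to }\lambda.
\end{equation}
Indeed, by \cite[22.14]{Lu03}, $\ba_{E_\lambda}$ is the sum of $\min(p,p')$
over the pairs of beads, normalized to vanish at $\varnothing$. A step
increases this by $\int_y^\infty(2-G_\mu')=g-(2y-\xi)$, and increases $\omega$
by $2y-\xi$.
\end{abschnitt}

\begin{abschnitt}{\bf Two signs.}\label{signs}
In the rest of this section, $\xi$ is rational and not an integer. Then all
$f_E$ are $1$, and $\Con(W)=\Irr(W)$; see \cite[22.14, 22.25]{Lu03}. The
positions of the two runners alternate. For a position $y$ on the runner of
sign $\epsilon$, the sign
\[ c=\epsilon\,(-1)^{\#\{\text{beads}>y\}+\#\{\text{holes}\leq y\}}\]
depends neither on $y$ nor on the bipartition.

Call a step of content $y$ \emph{horizontal} if the position between $y-1$ and
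$y$ is a hole, and \emph{vertical} if it is a bead. Let $m$ be the number of
beads above $y$, and $m'$ the number of holes below $y-1$. Define
\[ (\theta,\eta)=\begin{cases}
\bigl(\epsilon(-1)^m,\ 1\bigr)&\text{for a horizontal step},\\
\bigl(1,\ c^{m'}(-1)^{m'(m'-1)/2}\bigr)&\text{for a vertical step}.
\end{cases}\]
For a path, let $\theta(\ft)$ and $\eta(\ft)$ be the products over its steps,
and put $\kappa(\ft)=\theta(\ft)\eta(\ft)$.

Suppose that $\ft,\ft'$ differ by interchanging two consecutive steps, of
contents $y>y'$.
\begin{itemize}
\item[(i)] If $y-y'>1$, the signs of each step do not depend on the order. So
$\kappa(\ft)=\kappa(\ft')$.
\item[(ii)] If $y-y'<1$, let $\epsilon,m$ refer to the step $y$ and $m'$ to
the step $y'$, each made first. When $y$ comes first, both steps are
horizontal, and both have $\theta=\epsilon(-1)^m=c(-1)^{m'}$. When $y'$ comes
first, both are vertical, with $m'$ and $m'+1$ holes below them. So
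$\eta(\ft)\eta(\ft')=\kappa(\ft)\kappa(\ft')=c(-1)^{m'}$.
\end{itemize}
\end{abschnitt}

\begin{lem}\label{pos}
Multiply each basis vector $\ft$ by $\eta(\ft)$. Let $D_k$ be the diagonal
matrix whose entry at $\ft$ is the value of $\theta v^g$ for the $k$th step.
Then $D_k^{-1}$, $X_kD_k^{-1}$ and $D_kT_kD_{k+1}^{-1}$ are bounded, and their
limits have non-negative entries.
\end{lem}

\begin{proof}
We have $g\geq0$. Equality means that there is no hole below $y$, and then
$\theta=1$. Similarly $g\geq2y-\xi$. Equality means that there is no bead
above $y-1$, and then $\theta=\epsilon$. This settles the first two matrices.

Consider a diagonal entry of the third. Let steps $k$ and $k+1$ have data
$y',\epsilon',\theta'$ and $y,\epsilon,\theta$, and let $\mu$ be the
bipartition between them. The $k$th step has $g=G_\mu(y')-1$. So the entry is
\[ \theta\theta'\,v^{G_\mu(y')-G_\mu(y)-1}\,d.\]

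If $y>y'$, the leading term of $d$ is $v$, and the entry is bounded. A
non-zero limit forces $\mu$ to have no hole in $(y'-1,y)$. Both steps are then
vertical, so the limit is $1$.

If $y<y'$, the leading term of $d$ is $-\epsilon\epsilon'v^{1+2(y-y')}$, and
again the entry is bounded. A non-zero limit forces $\mu$ to have no bead in
$(y-1,y')$. Both steps are then horizontal and their numbers $m$ differ by
$1$. So $\theta\theta'=-\epsilon\epsilon'$, and the limit is $1$.

Now consider an entry $(\ft,\ft')$ off the diagonal. Step $k$ of $\ft$ and
step $k+1$ of $\ft'$ have the same content $y$. Let $y'$ be the content of the
other step. The value of $g$ for the latter of the two steps of content $y$
exceeds that for the former by
\[ \phi(y-y'+1)-\phi(y-y')=\max(0,1-|y-y'|)=\deg o.\]
So the entry has degree $0$. Its sign is $\eta(\ft)\eta(\ft')$ times the two
values of $\theta$. This is $+$, by (\ref{signs})(i) and (ii).
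\end{proof}

\begin{prop}\label{gen}
There is a bijection $w\leftrightarrow(\fs,\ft)$ between $W$ and the pairs of
paths with a common end $\lambda$, with the following property. For bounded
$h$, the operator $\lim R(h)$ acts by
\[ (\fs,\ft)\mapsto\sum_{\ft'}\kappa(\ft)\kappa(\ft')\,
\lim\rho_\lambda(h)_{\ft\ft'}\,(\fs,\ft'),\]
where $\rho_\lambda$ is taken in the basis of (\ref{semi}).
\end{prop}

\begin{proof}
Work in the basis of Lemma~\ref{pos}. The minimal representatives of
$W_n/W_{n-1}$ have the basis elements $X_j^eT_j\cdots T_{n-1}$, where
$1\leq j\leq n$ and $e\in\{0,1\}$. We have
\[ X_j^eT_j\cdots T_{n-1}D_n^{-1}=(X_j^eD_j^{-1})(D_jT_jD_{j+1}^{-1})\cdots
(D_{n-1}T_{n-1}D_n^{-1}).\]
Since $D_n$ commutes with the Hecke algebra of $W_{n-1}$, induction on $n$
shows that every $\rho_\lambda(T_w)(D_1\cdots D_n)^{-1}$ has a non-negative
limit.

By \eqref{iso} and \eqref{aprime}, these limits form an orthonormal basis of
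$\bigoplus_\lambda M_{\dim E_\lambda}(\R)$ as $w$ varies. An orthogonal matrix
with non-negative entries is a permutation matrix, so they are the matrix
units. Thus, in the original basis, \eqref{iso} sends $T_w$ in the limit to
$\eta(\fs)\kappa(\ft)$ times the matrix unit at a pair $(\fs,\ft)$. The
formula follows.
\end{proof}

\begin{cor}
If $a$ does not divide $b$, then Theorem~\ref{main} holds in type $B_n$.
Moreover, $\{c_w\}$ is a cellular basis of $H$.
\end{cor}

\begin{proof}
By Propositions~\ref{wall} and~\ref{gen} and Lemma~\ref{cells}, the left cells
are obtained by fixing $\ft$, and such a cell affords $E_\lambda$. The
bijection $(\fs,\ft)\mapsto(\fs,\ft')$ lies in $\cA$, so it is an equivalence.
Since $w^{-1}\leftrightarrow(\ft,\fs)$, the axioms of a cellular basis follow,
with the bipartitions ordered by $\omega$.
\end{proof}

\section{Type $B_n$: integral ratio}

Now let $\xi=r$ be a positive integer. For $\bi\in\Z^n$, let $1_\bi\in H_K$ be
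the self-adjoint idempotent which projects onto the paths with contents $\bi$.

We shall deform the parameter of $t$ to $v^rz$. This multiplies the value $x$
of a step by $z^\epsilon$. Let $\mathcal R$ be the ring of fractions of
elements of $\Z[v^{\pm1},z^{\pm1}]$ whose denominator has highest
$v$-coefficient $\pm z^j$. The difference of two values $x$ with distinct
contents is a unit of $\mathcal R$. So $1_\bi$ deforms to a polynomial in the
$X_k$ over $\mathcal R$.

In particular, at $z=1$ the limit of $R(1_\bi)$ is a coordinate projection.
So each left cell has a \emph{sequence} $\bi$, and the cell of $W_k$ below it
has the sequence $(i_1,\dots,i_k)$. If $i_k\neq i_{k+1}$, the formula for $d$
shows that $s_k$ is a descent exactly when $i_k<i_{k+1}$.

\begin{lem}\label{moves}
Let $\Gamma$ be a left cell with sequence $\bi$.
\begin{itemize}
\item[(a)] If $|i_k-i_{k+1}|\geq2$, then $\Gamma$ is equivalent to a cell with
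sequence $s_k\bi$.
\item[(b)] If $i_k=i_{k+1}$, there is a bijection between the cells with
sequence $\bi$ which have the descent $s_k$ and those which do not.
Corresponding cells are equivalent and lie over the same cell of $W_{k-1}$.
\item[(c)] The star operation for $s_k,s_{k+1}$ changes $\bi$ only by
permuting $i_k,i_{k+1},i_{k+2}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (c) holds because $T_k$ and $T_{k+1}$ commute with the sum of the
idempotents for these permutations of $\bi$.

For (a) and (b), work over $\mathcal R$, and let $\equiv$ denote equality of
constant terms in $v$. In case (a), put $h=1_\bi T_k1_{s_k\bi}$. Here
$o\equiv1$, so $hh^*\equiv1_\bi$ and $h^*h\equiv1_{s_k\bi}$.

In case (b), put $p=c_{s_k}/(v+v^{-1})$ and
$h=v^{r-2i_k}1_\bi\,pX_k(1-p)$. The paths with contents $\bi$ come in pairs,
which differ by interchanging steps $k$ and $k+1$. Order each pair so that the
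first path takes step $k$ on the first runner. On such a pair,
$v^{r-2i_k}X_k=\operatorname{diag}(z,-z^{-1})$, and
\[ p\equiv\frac1{1+z^2}\begin{pmatrix}1&z\\z&z^2\end{pmatrix},\qquad
h\equiv\frac1{1+z^2}\begin{pmatrix}z&-1\\z^2&-z\end{pmatrix}.\]
Thus $hh^*\equiv1_\bi p$ and $h^*h\equiv1_\bi(1-p)$.

In both cases \eqref{iso} shows that $R(h)$ has $v$-degree $\leq0$. Its
constant term $\sigma$ is a matrix over $\Z[z,z^{-1}]$, and is a partial
isometry for all real $z>0$. A Laurent polynomial which is bounded for $z>0$
is constant. So $\sigma$ is independent of $z$, and is the matrix of a signed
bijection. It is therefore the limit of $R(h)$ at $z=v^\delta$, for all
sufficiently small $\delta\geq0$.

We read off its signs from Proposition~\ref{gen}, with $\xi=r+\delta$ and
$\delta>0$ rational. The non-zero entries of $\lim\rho_\lambda(h)$ equal $1$,
and they interchange steps $k$ and $k+1$. In case (a), all signs are $+$ by
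(\ref{signs})(i). In case (b), they are $c(-1)^{m'}$ by (\ref{signs})(ii).
Here $m'$ is the number of holes below $i_k-1$ after $k-1$ steps, and this
depends only on $\bi$.

So $\sigma$ or $-\sigma$ is the matrix of a bijection. Taking $\delta=0$, it
lies in $\cA$, and Lemma~\ref{cells} applies. Finally, $h$ is $1_\bi$ times an
element which commutes with the Hecke algebra of $W_{k-1}$. This gives the
last assertion of (b).
\end{proof}

\begin{abschnitt}{\bf Diagrams.}\label{diag}
For a bipartition, let $\sn(j)\in\{0,1,2\}$ be the number of beads at $j$.
Call $j$ a \emph{single} if $\sn(j)=1$. There are $2e+r$ singles, $e$ of them
on the second runner. The numbers $\ba'_E$ and $f_E=2^e$ depend only on $\sn$,
by \cite[22.14]{Lu03}.

A \emph{diagram} $\Delta$ consists of such a function $\sn$ and $e$ disjoint,
non-crossing arcs joining singles, with no free single under an arc. Let
$P_\Delta$ be the sum of the $2^e$ modules obtained by putting the free
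singles on the first runner, and one end of each arc on each runner. These are
the constructible representations \cite[22.24, 22.25]{Lu03}, and $P_\Delta$
determines $\Delta$.

Let $\Ind_iE_\mu$ be the sum of the $E_\lambda$ over the steps $\mu\to\lambda$
of content $i$. By Lemma~\ref{cells}(b), the left cells over a cell $\Gamma'$
of $W_{n-1}$ with $i_n=i$ together afford $\Ind_i[\Gamma']$. Moving one bead
gives the following rules for $\Ind_iP_\Delta$, according to
$(\sn(i-1),\sn(i))$.
\begin{itemize}
\item $(1,0)\to(0,1)$ and $(2,1)\to(1,2)$: the single changes position, taking
its arc with it if it has one.
\item $(2,0)\to(1,1)$: an arc joining $i-1$ and $i$ is created. We call it a
\emph{small arc at $i$}.
\item $(1,1)\to(0,2)$: the two singles disappear. If both were free, the
result is $0$. If they formed a small arc, it is removed and the result is
doubled. Otherwise their two partners are joined, or the only partner becomes
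free.
\end{itemize}
In the remaining cases the result is $0$.

We say that $\Delta$ has an \emph{ascent of height $h$ at $j$} if
$h=\sn(j)-\sn(j-1)>0$. In that case $\Ind_j^hP_{\Delta'}=h\,P_\Delta$ for a
unique diagram $\Delta'$. If $\Delta$ has a small arc at $j$, then
$\Ind_jP_{\Delta'}=P_\Delta$ for a unique $\Delta'$. For $n>0$, a diagram
without ascents has a small arc.
\end{abschnitt}

\begin{lem}\label{div}
The constituents of $[\Gamma]$ have the same function $\sn$. Their number,
counted with multiplicity, is divisible by $2^e$.
\end{lem}

\begin{proof}
The function $\sn$ and the multiset of contents determine each other. This
gives the first claim. Let $\varepsilon$ be the sum of the $1_\bi$ over this
multiset. It is the central idempotent for the modules with the function
$\sn$. Their Schur elements have a common leading term $2^ev^{2g}$.

By \eqref{iso}, $v^g\varepsilon$ has bounded coordinates. Its limit $u$ lies
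in $\Z^W$, since the $1_\bi$ are defined over $\mathcal R$. Again by
\eqref{iso}, we have $\|e_\Gamma u\|^2=2^{-e}\sum_E[\Gamma:E]$, and this is an
integer.
\end{proof}

\begin{prop}
Theorem~\ref{main} holds in type $B_n$ when $a$ divides $b$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. For $k<n$, induction
and (\ref{par}) allow us to replace the cell of $W_k$ below $\Gamma$ by any
other with the same representation. This replaces $\Gamma$ by an equivalent
cell. It keeps $i_{k+1},\dots,i_n$, because $X_{k+1},\dots,X_n$ commute with
the Hecke algebra of $W_k$.

In particular, if the diagram of that cell has an ascent of height $h$ at $j$,
we may arrange that its sequence ends in $h$ entries $j$. If it has a small
arc at $j$, we may arrange that its sequence ends in $j$.

\smallskip
\emph{Step 1.} Fix a diagram $\Delta'$ for $W_{n-1}$ and an integer $i$.
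Consider the cells with $i_n=i$ which lie over cells affording $P_{\Delta'}$.
We claim that they are all equivalent, and that they afford $P_\Delta$, where
$\Ind_iP_{\Delta'}$ is $P_\Delta$ or $2P_\Delta$.

We may fix the cell $\Gamma'$ of $W_{n-1}$. If $\Ind_iP_{\Delta'}=P_\Delta$,
there is only one such cell over $\Gamma'$, by Lemma~\ref{div}. Otherwise
$\Delta'$ has a small arc at $i$, and we may assume that the sequence of
$\Gamma'$ ends in $i$. By Lemma~\ref{div}, $\Gamma'$ is then the only cell
ending in $i$ over its cell of $W_{n-2}$. So Lemma~\ref{moves}(b), with
$k=n-1$, splits the cells in question into two halves with equal
representations. Each half affords $P_\Delta$ and is therefore a single cell,
and the two are equivalent.

This proves the claim. By (\ref{diag}), it also proves
Theorem~\ref{main}(a).

\smallskip
\emph{Step 2.} Let $\Gamma$ afford $P_\Delta$ and let $i=i_n$. Let
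$\Delta',\Delta''$ be the diagrams of the cells of $W_{n-1},W_{n-2}$ below it.
By Step~1, it suffices to pass to an equivalent cell for which $(\Delta',i)$
depends only on $\Delta$.

Suppose that $\Delta$ has no ascent, and fix a small arc at $j$. The rules in
(\ref{diag}) show that $\Delta$ has a small arc at $i$. If $i\neq j$, then
$|i-j|\geq2$, and $\Delta'$ has a small arc at $j$. Arrange that the sequence
ends in $j,i$, and apply Lemma~\ref{moves}(a). So we may take $i=j$, and this
determines $\Delta'$.

Now suppose that $\Delta$ has an ascent, and fix one, of height $h$ at $j$. We
make the sequence end in $h$ entries $j$, which again determines $\Delta'$.
There are three cases to consider.

If $|i-j|\geq2$, then $\Delta'$ has the same ascent. Arrange that $h$ entries
$j$ precede $i$, and apply Lemma~\ref{moves}(a) $h$ times.

If $|i-j|=1$, then $\Delta'$ has an ascent of height $h+1$ at $j$, so $h=1$.
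Arrange that the sequence ends in $j,j,i$. By Lemma~\ref{moves}(b), we may
assume that exactly one of $s_{n-2},s_{n-1}$ is a descent. The star operation
changes whether $s_{n-1}$ is a descent. By Lemma~\ref{moves}(c), the new
sequence therefore ends in $j,i,j$ or $i,j,j$.

There remains the case where $i=j$, $h=2$ and $l=i_{n-1}\neq j$. If
$|l-j|\geq2$, Lemma~\ref{moves}(a) leads to the first case. If $|l-j|=1$, then
$\Delta''$ has an ascent at $j$, and we arrange that the sequence ends in
$j,l,j$. The star operation changes this to $l,j,j$, as required, or to
$j,j,l$, which is the second case.
\end{proof}

\section{The remaining types}

In this section (P1)--(P15) hold by (\ref{known}), and only
Theorem~\ref{main}(b) has to be proved.

\begin{abschnitt}{\bf Type $I_2(m)$.}
By \cite[(7.1)]{Ge05}, two distinct left cells have the same representation
only if they are the two large cells, and either $m$ is odd or
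$L(s_1)\neq L(s_2)$. We use the formulas of \cite[Chap.~7]{Lu03}.

If $m$ is odd, both $W$-graphs are paths on $m-1$ vertices with alternating
labels and all weights $1$. Reversing one path gives the equivalence. If
$L(s_2)>L(s_1)$, then $c_xc_{s_1}=c_{xs_1}$ for all $x$ in the large cell with
descent $s_2$. So $x\mapsto xs_1$ is an equivalence.
\end{abschnitt}

\begin{abschnitt}{\bf Equal parameters.}\label{equal}
Here the structure constants of $J$ are non-negative. Let
$[\Gamma]\cong[\Gamma']$, and let $d$ be the distinguished involution in
$\Gamma$. Call $x\in\Gamma^{-1}\cap\Gamma'$ a \emph{unit} if
$t_xt_{x^{-1}}=t_d$. Right multiplication by $t_x$ is then an isometry
$\R^\Gamma\to\R^{\Gamma'}$ with non-negative entries. So it is an equivalence,
by Lemmas~\ref{cells} and~\ref{PC}.

The set $\Gamma^{-1}\cap\Gamma'$ has
$\dim\operatorname{Hom}_W([\Gamma],[\Gamma'])$ elements. If $[\Gamma]$ is
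irreducible, its only element is a unit.

Suppose that $[\Gamma]=E\oplus E'$ with $E\not\cong E'$. Write
$\Gamma^{-1}\cap\Gamma=\{d,y\}$ and $\Gamma^{-1}\cap\Gamma'=\{x_1,x_2\}$. Then
$t_y^2=t_d+mt_y$ and $t_{x_i}t_{x_i^{-1}}=t_d+m_it_y$, with integers
$m,m_i\geq0$. By the Schur relations for $J$, both $t_d+t_y^2$ and
$\sum_it_{x_i}t_{x_i^{-1}}$ have the eigenvalues $f_E$ and $f_{E'}$ on the
corresponding characters of $t_dJt_d$. Hence $m_1+m_2=m$ and
$f_E+f_{E'}=4+m^2$. So a unit exists if $f_E+f_{E'}\leq5$, and both $x_i$ are
units if $f_E+f_{E'}=4$.

This covers type $H_3$, all families in type $H_4$ except the largest, and the
exceptional two-element families in types $E_7$ and $E_8$. Indeed, all these
families have at most two elements, and in the two-element ones the numbers
$f_E$ are $2,2$ or $(5\pm\sqrt5)/2$.

Let $\mathbf c$ be any other two-sided cell of a Weyl group. Lusztig
\cite[\S3]{Lu87} attaches to $\mathbf c$ a finite group $\mathcal G$, and to
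each left cell $\Gamma\subseteq\mathbf c$ a subgroup $H_\Gamma$, whose
conjugacy class is determined by $[\Gamma]$. His conjecture
\cite[3.15]{Lu87}, proved in \cite{BFO}, states that
\[ J_{\mathbf c}\cong K_{\mathcal G}(Y\times Y),\qquad
Y=\textstyle\coprod_\Gamma\mathcal G/H_\Gamma.\]
The $t_w$ correspond to the irreducible equivariant bundles, and the
distinguished involutions to the diagonals of the orbits. If
$[\Gamma]\cong[\Gamma']$, the two orbits are isomorphic. The trivial line
bundle on the graph of an isomorphism is a unit.
\end{abschnitt}

\begin{abschnitt}{\bf Type $H_4$.}
Number the generators along the diagram, with $s_1s_2$ of order $5$. Let $W_I$
be the parabolic subgroup of type $H_3$. By Alvis \cite{Al87}, the largest
family carries three left cell representations, of dimensions $436$, $326$ and
$392$. They contain with multiplicity one an irreducible $E$ of dimension $6$,
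$8$ and $10$, respectively, which occurs in no other left cell representation.
So we must show that all lines of $\bar E$ are equivalent.

The rotation subgroup of $W$ maps onto $\mathfrak A_5\times\mathfrak A_5$, and
that of $W_I$ onto the diagonal. We may take $E$ to be induced from an
irreducible representation of one factor, of dimension $k=3,4,5$. For $k=3$ we
take $E=\Lambda^2V$, where $V$ is the reflection representation. The
restriction of $E$ to $W_I$ has two constituents, each of dimension $k$.

The two-sided cell of $W_I$ containing such a constituent has $k$ left cells,
all equivalent. So every equivalence class of lines has at least $k$ elements.
Suppose that there are two classes. Each then consists of one line over each
left cell of such a two-sided cell. Within a class, $s_1,s_2,s_3$ are descents
of the same number $k'$ of lines. The same holds for $s_4$, by the star
operation for $s_3,s_4$.

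If $k=3$, a line has at most two descents, since $\Lambda^2V$ has no vector
fixed by a parabolic subgroup of rank $3$. So $4k'\leq6$, and $k'\leq1$ in
both classes. But $s_1$ is a descent of three lines, a contradiction.

If $k=4$ or $5$, then $k'\in\{2,3\}$. By (\ref{equal}), all elements of the
two-sided cell of $W_I$ are units. So the lines of a class span a simple
$\cA_I$-module, on which the ring $J$ of $W_I$ acts by integer matrices. That
ring consists of the integer matrices in $\cA_I$, so it contains the ring $J'$
of $\langle s_1,s_2\rangle$.

As a $J'$-module, our span is the sum of the two Galois conjugate simple
modules of dimension $2$, and of a module of dimension $k-4$. Since $s_4$
commutes with $s_1$ and $s_2$, the lines with descent $s_4$ span a
$J'$-submodule. It has a rational character, so it contains both conjugate
modules or neither. Hence $k'\in\{0,1,4,5\}$, a contradiction.
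\end{abschnitt}

\begin{abschnitt}{\bf Type $F_4$.}
By symmetry and (\ref{equal}), we may assume that $s_1,s_2$ have weight $a$
and $s_3,s_4$ have weight $b>a$. Let $\alpha$ be the linear character which is
$-1$ on $s_1,s_2$ and $1$ on $s_3,s_4$, and let $\beta=\alpha\sgn$. Let $V$ be
the reflection representation and $N=S^2V-1$. Let $U_1$ and $U_2$ be the
irreducibles of dimension $2$ which are trivial on $s_3,s_4$ and on $s_1,s_2$,
respectively. Up to linear characters, the irreducibles are
\[ 1,\ U_1,\ U_2,\ U_1U_2,\ V,\ \Lambda^2V,\ VU_1,\ VU_2,\ N,\ E_{12},\
E_{16}.\]

We use the following facts from \cite[\S4]{Ge04} and \cite[22.27]{Lu03}, with
the correction noted in \cite{Ge04}. The reducible left cell representations
are
\[ U_1U_2+E_{16},\qquad\Lambda^2V+E_{12}+E_{16},\qquad
\alpha\Lambda^2V+E_{12}+E_{16},\]
together with the following ones and their twists by $\sgn$ when $b=2a$:
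\begin{equation}\label{two}
\alpha+VU_1,\qquad U_2+N,\qquad N+VU_1.
\end{equation}
If $E$ does not occur in these last six, then $\ba_E$ is linear in $(a,b)$ for
$0<a<b$. We have $\ba_{\alpha N}=2a+2b$ and $\ba_{\beta N}=6b-2a$.

Apart from $N+VU_1$ and its twist, each left cell representation has a
constituent $E$ of dimension $\leq9$, with multiplicity one, which occurs in
no other. We show that all lines of $\bar E$ are equivalent. If $\dim E=2$,
the star operation does this.

\smallskip
\emph{Choice of parameters.} If $\ba'_E$ is linear for $0<a<b$, then $\cA_E$
is independent of $b/a$. Indeed, let $\mu^2$ be the leading monomial of the
two-parameter Schur element $c_E$, and let $\varepsilon_E$ be the central
idempotent. Then $\cA_E$ is spanned by the limits of the
$R(\mu^{-1}\varepsilon_ET_w)$. Their entries are of the form $f/(\mu c_E)$,
where $f$ is a Laurent polynomial in $v^a,v^b$. They are bounded for all real
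$b/a>1$. So every non-constant monomial of $f/\mu^3$ has negative degree
throughout this open range, and the limit does not change.

By Lemma~\ref{cells}, we may therefore choose $b/a$ freely for every family
not involved in \eqref{two} or its twist.

\smallskip
\emph{A graph.} Assume that $b\neq2a$. Let $I=\{s_1,s_2,s_3\}$,
$I'=\{s_2,s_3,s_4\}$ and $M=I\cap I'$. The left cell representations of
$W_I$, $W_{I'}$ and $W_M$ are irreducible, and the restrictions of $E$ to
$W_I$ and $W_{I'}$ are multiplicity-free. Each line of $\bar E$ lies in one
constituent for $I$ and one for $I'$, and we join these two by an edge. All
lines in one constituent are equivalent, by (\ref{par}) and the theorem for
type $B_3$. So it is enough that this graph be connected.

For $\psi\in\Irr(W_M)$, the lines over a fixed cell affording $\psi$ match the
constituents for $I$ containing $\psi$ with those for $I'$ containing $\psi$.
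Let $w_I,w_{I'},w_M$ be the longest elements. The elements $w_Iw_M$ and
$w_{I'}w_M$ are reflections of length $5$. They generate a group of type $B_2$
acting on the plane fixed by $W_M$, and $(w_Iw_Mw_{I'}w_M)^2w_M=w_0$. As the
lengths add up, we obtain
\[ (T_{w_I}T_{w_{I'}})^2=T_{w_0}T_{w_M}^3.\]
So all eigenvalues of $T_{w_I}T_{w_{I'}}$ on the multiplicity space of $\psi$
have the same degree.

The trace on that space is $\sum x_iy_jc_{ij}^2$. Here $x_i$ and $y_j$ are the
eigenvalues of $T_{w_I}$ and $T_{w_{I'}}$, whose degrees are the values of
$\omega$ on the constituents. The limit of $c_{ij}^2$ is $1$ for matched pairs
and $0$ otherwise. Comparing the trace with the determinant gives a rule:
\emph{if $\psi$ occurs more than once, the two constituents with largest
$\omega$ are not matched}. The values of $\omega$ are distinct in all our
uses. Taking inverses gives the same rule for the smallest $\omega$.

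Let $\sr$ be the reflection representation of $W_I$, and $\su$ the restriction
of $U_1$. Let $\sr'$ and $\su'$ be the reflection representation of $W_{I'}$
and the restriction of $U_2$. Primes always refer to $W_{I'}$. Then
\[ \omega(1)=3\omega(\sr)=6a+3b,\quad\omega(\su)=3b,\quad
\omega(1')=3\omega(\sr')=3a+6b,\quad\omega(\su')=3a.\]
Twisting by $\alpha$ or $\beta$ changes the sign of $a$ or $b$, respectively.
On $W_M$, both $\sr$ and $\sr'$ are the sum of $1$ and the irreducible of
dimension $2$, while $\su=1+\alpha$ and $\su'=1+\beta$.

Applying the rule to the $\psi$ of multiplicity $\leq2$ gives the following
paths. Each row lists all the constituents.
\[\renewcommand{\arraystretch}{1.15}
\begin{array}{l|l|l}\hline
E&\text{parameters}&\text{paths}\\\hline
V&b>2a&(1,\sr',\sr,1')\\
\Lambda^2V&b>2a&(\alpha\beta\sr,\sr',\sr,\alpha\beta\sr')\\
U_1U_2&b>2a&(\su,\su',\beta\su,\alpha\su')\\
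VU_1&b\neq2a&(1',\sr,\alpha\sr',\su,\sr',\alpha\sr,\alpha')\\
VU_2&b<2a&(1,\su',\beta\sr,\sr',\sr,\beta\sr',\beta)\\
N&b\neq2a&(\sr,\alpha\sr',\su),\ (\sr',\beta\sr,\su'),\ (1),\ (1')\\
\alpha N&b>2a&(\alpha\sr,\alpha\sr'),\
(\su,\sr',\alpha\beta\sr,\alpha\su'),\ (\alpha),\ (\alpha')\\\hline
\end{array}\]
Each row also serves for the twist by $\sgn$. The first two serve for all
twists, since $b>2a$ and the comparisons used are then decided by the
coefficient of $b$. This settles all $E$ except the twists of $N$.

For $N$, the character $\psi=1$ matches $\{1,\su,\sr\}$ with
$\{1',\su',\sr'\}$, and by the rule $1$ is not matched with $1'$. So the graph
is connected, and likewise for $\alpha\beta N$.

\smallskip
\emph{The representations $\alpha N$ and $\beta N$.} For $\alpha N$, the
character $\psi=\alpha$ matches $\{\su,\alpha,\alpha\sr\}$ with
$\{\alpha',\alpha\sr',\alpha\su'\}$. The $x_i$ are $v^{3b}$, $v^{3b-6a}$ and
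$-v^{b-2a}$. The $y_j$ have degrees $6b-3a$, $2b-a$ and $-3a$. So the trace
has degree at most $5b-5a$.

Suppose that $\alpha'$ were matched with $\su$ or $\alpha$. The terms for
$(\su,\alpha')$ and $(\alpha,\alpha')$ have the same sign, so their sum would
have degree $\geq9b-9a$. All other terms have degree at most
$\max(7b-5a,5b-a)<9b-9a$, a contradiction. So $\alpha'$ is matched with
$\alpha\sr$. Hence there are at most two classes of lines, and each meets
$\alpha'$ or $\alpha\su'$. Twisting by $\sgn$ gives the same statement for
$\beta N$, with $\beta'$ and $\su'$.

Let $E$ be $\alpha N$ or $\beta N$, and let $\Gamma_1,\dots,\Gamma_9$ be its
lines. Each $\Gamma_i^{-1}\cap\Gamma_j$ has a single element $w$. By
\eqref{iso}, in an orthonormal basis along the lines,
$\lim v^{-\ba'_E}\rho_E(T_w)$ is the $(i,j)$ matrix unit times a sign
$\sigma_{ij}=\sigma_{ji}$. For all other $w$ this limit is $0$.

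By Lemma~\ref{cells}(c), $\Gamma_j\approx\Gamma_k$ exactly when columns $j$
and $k$ of $(\sigma_{ij})$ are proportional. By symmetry, the rows are
proportional in the same cases. So it suffices to find a line $j$ with
$\sigma_{jj}=1$ in each of the two constituents just named. For this we need
an element $T_w$ which has the eigenvalue $+v^{\ba'_E}$ on that constituent.

Put $y=s_3s_2s_3$. Each of the following products is a basis element $T_w$. We
evaluate it on the vector of the constituent on which $W_M$ acts by $\alpha$
(first two rows) or by $\beta$ (last two rows).
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l|l}\hline
E&\text{constituent}&T_w&\text{eigenvalue}\\\hline
\alpha N&\alpha'&T_{w_{I'}}T_{s_2}^{-1}&(-v^{6b-3a})(-v^a)=v^{6b-2a}\\
\alpha N&\alpha\su'&T_{w_0}T_{w_{I'}}^{-1}T_y&
v^{4b-4a}(-v^{3a})(-v^{2b-a})=v^{6b-2a}\\
\beta N&\beta'&T_{w_0}T_{w_{I'}}^{-1}T_{s_2}&
v^{4a-4b}\,v^{6b-3a}\,v^a=v^{2a+2b}\\
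\beta N&\su'&T_{w_{I'}}T_y^{-1}&v^{3a}\,v^{2b-a}=v^{2a+2b}\\\hline
\end{array}\]
These are the required eigenvalues.

\smallskip
\emph{The case $b=2a$.} Only $N+VU_1$ and its twist remain. We treat the
twist; for the other, replace descent sets by their complements. Counting
fixed vectors as in (\ref{par}), we find that the lines of $\alpha\beta N$
have the descent sets
\[ 13,\ 14,\ 24,\ 1,\ 2,\ 2,\ 3,\ 3,\ 4,\]
where $i$ stands for $s_i$. The two cells which also contain $\alpha\beta U_2$
have the descent sets $3$ and $4$.

Star operations join the other seven into the chains $(2,13,14,24,3)$ and
$(1,2)$. A line with descent $s_2$ lies in a constituent of dimension $3$ for
$W_{I'}$, whose left cell representations are still irreducible. So its class
has at least three elements, and the two chains belong to the same class.

This completes the proof of Theorem~\ref{main}.
\end{abschnitt}

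\end{document}
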